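\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Tvir}{T^{\mathrm{vir}}}
\newcommand{\Cond}{\mathrm{Cond}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{\large\textbf{ON RATIONAL SIMPLE CONNECTEDNESS OF 2-FANO MANIFOLDS}}
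\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the spaces of genus 0 stable maps to Fano manifolds with positive second Chern character. We show that such a manifold has exactly one minimal dominating family of rational curves, that the members through a general point form an irreducible variety, and that the family contains very twisting surfaces. In Picard number 1 we prove that the manifold is strongly rationally simply connected. We do not assume that it is covered by lines, or that any space of stable maps has the expected dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

Gromov-Witten invariants of Fano complete intersections in genus 0 and 1 are accessible by localization and reconstruction (\cite{Giv96}, \cite{Hu22}). Such computations see the spaces of stable maps only through their virtual classes. The birational geometry of the spaces themselves is tied to the second Chern character of the target, which enters their virtual canonical class \cite{dJS17}. A complete intersection of multidegree $(d_1,\dots,d_r)$ in $\PP^N$ has $\ch_2=\frac12(N+1-\sum d_i^2)\mathsf{h}^2$. This is positive exactly in the Tsen-Lang range $\sum d_i^2\leq N$.

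A complex Fano manifold $X$ of dimension $\geq 2$ is \emph{2-Fano} if $\ch_2(T_X)\cdot S>0$ for every surface $S\subset X$. De Jong and Starr \cite{dJS07} introduced this condition in search of a second order analogue of the rational connectedness of Fano manifolds. The expectation is that a 2-Fano manifold of Picard number 1 is \emph{rationally simply connected}: spaces of rational curves of large degree through general points should be rationally connected. This property was established for complete intersections of low degree (\cite{HS05}, \cite{Sta06}, \cite{dJS06}) and for homogeneous spaces \cite{dJHS11}, using the explicit geometry of their lines. For abstract 2-Fano manifolds the closest earlier results produce, under mild conditions, covering families of rational surfaces \cite{dJS07} and of planes \cite{AC12}.

In this paper we prove the expected statement, for any number of points. A dominating family of rational curves is called \emph{minimal} if its members through a general point $x$ form a proper scheme $H_x$. The main results are as follows.

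\begin{theorem}[= Theorem \ref{thm-unique}]\label{thm-unique-intro}
A 2-Fano manifold, of any Picard number, has exactly one minimal dominating family $M$ of rational curves. For general $x$, the scheme $H_x$ is irreducible and has positive dimension.
\end{theorem}

Whether a positive dimensional $H_x$ must be irreducible is a well-known question for Fano manifolds of Picard number 1; see \cite{Hwa01} and \cite{KK04}.

\begin{theorem}[= Theorem \ref{thm-twisting}]\label{thm-twisting-intro}
For a 2-Fano manifold of any Picard number, the family $M$ contains very twisting ruled surfaces.
\end{theorem}

Let $\overline{M}_{e,m}$ be the irreducible component of the space of $m$-pointed genus 0 stable maps that contains the trees of $e$ free members of $M$. By Theorem \ref{thm-unique-intro} it is well defined and depends only on $X$.

\begin{theorem}[= Theorem \ref{thm-RSC}]\label{thm-RSC-intro}
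Let $X$ be a 2-Fano manifold of Picard number 1. Then $X$ is strongly rationally simply connected. Namely, for every $m\geq 1$ and all sufficiently large $e$, the evaluation map
\[
\ev:\overline{M}_{e,m}\rightarrow X^m
\]
is surjective, and its general fiber is irreducible and rationally connected.
\end{theorem}

In particular this applies to every smooth complete intersection with $\sum d_i^2\leq N$. For the consequences of strong rational simple connectedness for weak approximation over function fields, see \cite{Has10}.

The main difficulty is that nothing is known about the non-free curves on $X$. They may create excess components and bad singularities in the spaces of stable maps. Each of the three proofs deals with this in a different way.

For Theorem \ref{thm-unique-intro} we show that each component of the space of 2-pointed curves through a general point has a structure of log Fano type, however singular it is. We then apply the connectedness principle to its non-klt locus.

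For Theorem \ref{thm-twisting-intro} we use free curves only. The existence of twisting surfaces is reduced to a slope inequality for the tangent bundle of $H_x$. We prove it with Zak's theorem on tangencies, an idea which Hwang used for the stability of tangent bundles \cite{Hwa01}.

For Theorem \ref{thm-RSC-intro} we do not study chains of curves joining two points, whose rational connectedness is a hypothesis in \cite{dJHS11}. We construct one curve on which the relative tangent bundle of an evaluation map is nef. The rest follows from the pseudo-effectivity of relative canonical bundles and Hodge theory.

We do not determine the Picard number of a 2-Fano manifold, and we obtain no theorem on rational points over function fields of surfaces. The method of \cite{dJHS11} for the latter problem needs curves of degree 1. Our results leave the following open.

\begin{question}
Does the class of the unique minimal family generate $H_2(X;\mathbb{Z})$ for every 2-Fano manifold $X$?
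\end{question}

The plan of the paper is as follows. Section \ref{sec:recap} collects known facts on rational curves. In Section \ref{sec:canonical} we study the canonical class of spaces of stable maps, and in Section \ref{sec:unique} we deduce Theorem \ref{thm-unique-intro}. Theorem \ref{thm-twisting-intro} is proved in Section \ref{sec:twisting}, except for some explicit cases which are treated in Appendix \ref{sec:appendix}. Section \ref{sec:criterion} gives a criterion for the fibers of a morphism to be rationally connected, which we apply in Section \ref{sec:RSC}.

\section{Recap of rational curves on Fano manifolds}\label{sec:recap}

We work over $\CC$. Throughout, $X$ is a 2-Fano manifold of dimension $n$, and $c_1=c_1(T_X)$. The \emph{degree} of a curve in $X$ is its anticanonical degree. An irreducible variety or Deligne-Mumford stack is \emph{rationally connected} if a smooth projective model of its coarse space is. The relative tangent bundle of a morphism $g$, where $g$ is smooth, is denoted by $T_g$.

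We use freely the following facts (\cite[II.3, II.7]{Kol96}). They hold for curves in a smooth separated Deligne-Mumford stack $W$.
\begin{enumerate}
\item[(i)] A general deformation of a free curve avoids a given closed subset of codimension 2.
\item[(ii)] A tree $C$ of rational curves in $W$ with $H^1(C,T_W(-q))=0$, for a smooth point $q$, deforms to a free curve.
\item[(iii)] If moreover $H^1(C,\mathcal{E}(-q_1-\dots-q_j))=0$ for a vector bundle $\mathcal{E}$, then all summands of $\mathcal{E}$ on a general smoothing have degree $\geq j-1$.
\end{enumerate}

A genus 0 stable map $f$ to $X$ is \emph{free} if $f^*T_X$ is nef on every component. The free maps form an open substack. It is smooth over the stack of prestable curves, and each evaluation map is smooth on it. The normal bundle of a gluing map is the sum, over the nodes, of the products of the two tangent lines. Every rational curve through a very general point of $X$ is free.

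Let $M$ be a connected component of the space of free rational curves that are birational onto their images. Let
\[
\pi:U\rightarrow M,\qquad u:U\rightarrow X
\]
be the universal $\PP^1$-bundle and the evaluation map, and put $\psi=\omega_\pi$ and $H_x=u^{-1}(x)$. Then $M$ is minimal if the smooth scheme $H_x$ is projective for general $x$. A family of smallest degree is minimal.

On a fiber $\ell$ of $\pi$, the surjection $T_U|_\ell\rightarrow u^*T_X|_\ell$ is an isomorphism on cohomology. Therefore
\begin{equation}\label{eq-Tu}
T_u|_\ell\cong\cO(-1)^{\oplus p},\qquad p=\dim H_x=c_1\cdot \ell-2.
\end{equation}

\begin{theorem}[{\cite{Keb02}, \cite[Theorem 1.4]{AC12}}]\label{thm-AC}
Let $M$ be minimal with $p\geq 1$. Let $H$ be a component of $H_x$ for general $x$, and $L=\psi|_H$.
\begin{enumerate}
\item[(i)] The tangent map $\tau:H\rightarrow\PP^{n-1}$ is a finite morphism, and $L=\tau^*\cO(1)$.
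\item[(ii)] The divisor $-2K_H-pL$ is ample.
\item[(iii)] Either $H$ has Picard number 1, or for some $s\geq 1$ it is one of the following: $\PP^s\times\PP^s$, $\PP^s\times\PP^{s+1}$ or $\PP^s\times Q^{s+1}$, with $L=\cO(1,1)$; or $\PP_{\PP^{s+1}}(\cO(2)\oplus\cO(1)^{\oplus s})$ or $\PP_{\PP^{s+1}}(T_{\PP^{s+1}})$, with $L$ the tautological quotient.
\end{enumerate}
\end{theorem}

We also need the connectedness principle in the following form. The divisor $B$ may have negative coefficients.

\begin{theorem}[{\cite{Bir24}, \cite{FS23}}]\label{thm-connected}
Let $N\rightarrow N'$ be a birational morphism of normal projective varieties. Let $B$ be a $\QQ$-divisor on $N$ whose pushforward $B'$ to $N'$ is effective, and such that $D=-(K_N+B)$ is $\QQ$-Cartier and nef. If the non-klt locus of $(N,B)$ is disconnected, then $N$ is covered by rational curves on which $D$ has degree 0.
\end{theorem}

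Indeed, $(N',B')$ is a generalized Calabi-Yau pair with nef part $D$. Its non-klt locus is disconnected, by the Koll\'ar-Shokurov theorem for $N\rightarrow N'$. The cited papers show that such a pair is crepant birational to a $\PP^1$-fibration whose boundary contains two horizontal components of coefficient 1. The nef part then has degree 0 on the fibers. If $\ch_2(T_X)$ lies in the interior of the nef cone, the divisor $D$ used below is big, and the Koll\'ar-Shokurov theorem alone suffices.

\section{The canonical class of spaces of stable maps}\label{sec:canonical}

For a family of stable maps with projection $\pi$ and map $f$, put
\[
\theta=\pi_*f^*\ch_2(T_X).
\]
This class is nef. It has positive degree on a curve in the base exactly when the corresponding maps sweep out a surface. The formulae for virtual canonical classes in this section are instances of \cite{dJS17}. Our purpose is to compare them with the actual canonical class.

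\subsection{The conductor}

\begin{lemma}\label{lem-conductor}
Let $\mathcal{F}$ be a Deligne-Mumford stack with a perfect obstruction theory and virtual tangent complex $\Tvir$. Let $\cN$ be the normalization of a component whose general point is unobstructed. Then the generic identification of $\Tvir$ with $T_{\cN}$ gives
\[
(\det\Tvir)^{-1}=\omega_{\cN}(\Cond)
\]
with an effective divisor $\Cond$.
\end{lemma}

\begin{proof}
Locally the obstruction theory is given by equations $g_1=\dots=g_c=0$ in a smooth variety, where $c$ is the codimension of the component. The left hand side is generated by the Poincar\'e residue form, whose denominator is a maximal minor of the Jacobian matrix of $g$. If $g$ is a regular sequence, then $\Cond$ is the usual conductor, which is effective.

In general, write the $g_i$ in terms of generators of the ideal of the component. On the component, the minor of $g$ is a combination, with regular coefficients, of the corresponding minors of the generators. So along any divisor its order is at least that of the minor of $c$ general linear combinations of the generators. These form a regular sequence.
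\end{proof}

\begin{lemma}\label{lem-degree3}
Every free rational curve on $X$ has degree $\geq 3$.
\end{lemma}

\begin{proof}
Consider 1-pointed stable maps of degree $k$, with section $\sigma$. Each node cuts off a tail not containing the marked point. Let $A_j$ be the boundary divisor where the tail has degree $j$, and let $\cS$ be the divisor of tails in the universal curve. Then $\omega_\pi(2\sigma)=\pi^*\psi^{-1}(\cS)$, and the stack of prestable curves has first Chern class $2\sum A_j-\psi$. Grothendieck-Riemann-Roch gives
\[
c_1(\Tvir)=\theta+\ev^*c_1+\Big(\frac k2-1\Big)\psi+\sum_j\Big(2-\frac j2\Big)A_j.
\]

Suppose that a free curve has degree $k=2$, and let $\cN$ be the normalization of its component. Then $\ev:\cN\rightarrow X$ is generically finite, with an effective ramification divisor $\mathrm{Ram}$. By Lemma \ref{lem-conductor},
\[
\theta+\tfrac32A_1+\Cond+\mathrm{Ram}\equiv 0.
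\]
The left hand side is positive on a general complete intersection curve, a contradiction.
\end{proof}

\subsection{Two marked points}

Fix a very general point $x\in X$. Let $\mathcal{F}$ be the stack of genus 0 stable maps $(C,p_1,p_2,f)$ with $f(p_1)=x$. Take an irreducible component whose general member has irreducible domain, of degree $k$. It has dimension $k-1$. Let $\cN$ be its normalization and $N$ the coarse space of $\cN$.

Let $\Delta$ be the divisor where a node separates $p_1$ from $p_2$. Every other node cuts off an unmarked \emph{tail}, and we define $A_j$ and $\cS$ as above using these tails. All these divisors are pulled back from the stack of prestable curves with degrees assigned to their components.

\begin{proposition}\label{prop-logFano}
There are a $\QQ$-divisor $B$ on $N$ and a birational morphism $N\rightarrow N'$ to a normal projective variety, with the following properties.
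\begin{enumerate}
\item[(i)] $-(K_N+B)$ is $\QQ$-Cartier and numerically equivalent to $\theta+\frac12\ev_2^*c_1$.
\item[(ii)] $(N,B)$ is klt at every free map outside $\Delta$.
\item[(iii)] The pushforward of $B$ to $N'$ is effective.
\item[(iv)] Every connected component of $\Delta$ contains a prime divisor of coefficient $\geq 1$ in $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
We construct $B$ on $\cN$. Passing to the coarse space changes a coefficient $b$ into $1-(1-b)/\nu$ for an integer $\nu\geq 1$, which preserves all the assertions.

\emph{Step 1: definition of $B$.} The relative form with residues $\pm1$ along the two sections gives $\omega_\pi(\sigma_1+\sigma_2)=\cO(\cS)$. The differential $df$ is a section of $f^*T_X\otimes\omega_\pi$, hence of $f^*T_X(\cS-\sigma_1)$, and it is nonzero on each fiber. So
\[
T'=\mathrm{Cone}\big(\cO\xrightarrow{\ df\ }R\pi_*f^*T_X(\cS-\sigma_1)\big)
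\]
is a perfect complex of amplitude $[0,1]$. Where the domain is irreducible, it is the tangent bundle of $\cN$. By Grothendieck-Riemann-Roch,
\begin{equation}\label{eq-c1T'}
c_1(T')=\theta+\frac12\ev_2^*c_1+\sum_j\frac j2A_j.
\end{equation}

We compare $T'$ with $\Tvir$, which is an extension of the tangent complex of the stack of curves by $R\pi_*f^*T_X(-\sigma_1)$. The comparison can be made on the smooth stack of curves with a vector bundle, at the generic points of its boundary. There are three contributions.
\begin{itemize}
\item Passing from $R\pi_*f^*T_X(-\sigma_1)$ to $R\pi_*f^*T_X(\cS-\sigma_1)$ adds $\sum jA_j$ to the determinant, since $\cO(\cS)$ has degree $-1$ on a tail.
\item The logarithmic tangent complex of the stack of curves is $R\pi_*\cO(-\cS)[1]$. Its determinant exceeds that of $\cO[1]$ by $\sum A_j$.
\item Passing from the logarithmic to the ordinary tangent complex adds $\Delta+\sum A_j$.
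\end{itemize}
Thus, compatibly with the generic identifications,
\[
\det\Tvir=\det T'\otimes\cO\Big(\Delta+\sum_j(2-j)A_j\Big).
\]
Define $B_0$ by $(\det T')^{-1}=\omega_{\cN}(B_0)$, and put $B=B_0+\sum\frac j2A_j$. Then (i) follows from (\ref{eq-c1T'}), and
\begin{equation}\label{eq-B}
B=\Cond+\Delta+\sum_j\Big(2-\frac j2\Big)A_j.
\end{equation}
At a free map, $\cN$ is smooth, the boundary has normal crossings, and $\Cond=0$. Only $j\geq 3$ occurs there, by Lemma \ref{lem-degree3}. This gives (ii).

\emph{Step 2: the contraction.} Embed $X$ in a projective space $\PP^r$. Let $\mathcal{Q}$ be the moduli stack of 2-pointed genus 0 stable quasimaps to $\PP^r$ of the relevant degree. It is smooth with projective coarse space, and contracting the tails defines a morphism $\cN\rightarrow\mathcal{Q}$ (\cite{MOP11}, \cite{CK10}). The divisor $\Delta$ is the pullback of the normal crossings boundary $\Delta_{\mathcal{Q}}$. Let $N'$ be the normalization of the image of $N$.

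We claim that a prime divisor $E$ which is not contracted in $N'$ has coefficient $\geq 0$ in $B$, and coefficient $\geq 1$ if $E\subset\Delta$. This implies (iii). It also implies (iv): the fibers of $N\rightarrow N'$ are connected, so each connected component of $\Delta$ is the preimage of a divisor in $N'$.

\emph{Step 3: the case $E\not\subset\Delta$.} A general map in $E$ has a component of degree $k_0$ carrying both markings, and maximal tails of degrees $k_1,\dots,k_s\geq 1$. The marked component passes through $x$, so it is free or constant. As a parametrized map it therefore depends on at most $k_0$ parameters. The image in $\mathcal{Q}$ is determined by this map and the positions of the tails, up to scaling. So
\[
k-2=\dim E\leq k_0+s-1,
\]
that is, $\sum_{i\geq 1}(k_i-1)\leq 1$. All tails have degree $\leq 2$. The coefficient of $E$ is $\geq 0$ by (\ref{eq-B}) and Lemma \ref{lem-conductor}.

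\emph{Step 4: the case $E\subset\Delta$.} We show that $E$ has coefficient $\geq 1$ already in $B_0$. Let $R=\CC[[t]]$, and let $\operatorname{Spec}R\rightarrow\cN$ be transversal to $E$ at a general point. The tangent space of $\cN$ at the generic point of this arc contains two lattices,
\[
\Lambda=T_{\cN}(-\log E)|_R,\qquad \Lambda'=H^0(T'|_R).
\]
We have $\det T_{\cN}|_R=t^{-1}\det\Lambda$ and $\det T'|_R=t^{l}\det\Lambda'$, where $l\geq 0$ is the length of $H^1(T'|_R)$. So it suffices to show that $\Lambda'\subset\Lambda$.

The map $\Lambda\rightarrow T_{\mathcal{Q}}(-\log\Delta_{\mathcal{Q}})|_R$ is injective modulo $t$. Indeed, $T_E$ injects into $T_{\mathcal{Q}}$ because $E$ is not contracted, while $t\partial_t$ vanishes in $T_{\mathcal{Q}}$ and has a nonzero residue along $\Delta_{\mathcal{Q}}$. Hence it is enough to see that $\Lambda'$ also maps into $T_{\mathcal{Q}}(-\log\Delta_{\mathcal{Q}})|_R$.

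Let $f:C\rightarrow X$ be the stable map over $R$, and $(C',\mathcal{L},\varphi)$ the associated quasimap, with $\varphi\in H^0(C',\mathcal{L})^{r+1}$. An element of $\Lambda'$ is represented by a section of $f^*T_{\PP^r}(\cS)$. Since $H^1(C,\cO(\cS))=H^1(C,\omega_\pi(\sigma_1+\sigma_2))=0$, it lifts through the Euler sequence to
\[
\xi\in H^0\big(C,f^*\cO(1)(\cS)\big)^{r+1}.
\]
The complement of the tails in $C$ is the complement of finitely many regular points in the surface $C'$. There $f^*\cO(1)(\cS)=\mathcal{L}$. So $\xi$ extends to an element of $H^0(C',\mathcal{L})^{r+1}$. The deformation $\varphi+\epsilon\xi$ keeps $C'$ fixed, so it is a logarithmic tangent vector of $\mathcal{Q}$. This proves the claim.
\end{proof}

\begin{corollary}\label{cor-connected}
Let $\Sigma\subset N$ be the union of $\Delta$ and the locus of non-free maps. Then $\Delta$ lies in a single connected component of $\Sigma$.
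\end{corollary}

\begin{proof}
Parametrized $j$-fold covers through $x$ depend on $k/j+2j-2$ parameters. For $j\geq 2$ this is less than $k$, by Lemma \ref{lem-degree3}. So a general map in $N$ is birational onto its image. Along a curve in $N$ through such a map, either the image or the second marked point moves. Thus the nef class $\theta+\frac12\ev_2^*c_1$ is positive on that curve.

By Theorem \ref{thm-connected}, the non-klt locus of $(N,B)$ is connected. It lies in $\Sigma$ and meets every connected component of $\Delta$, by Proposition \ref{prop-logFano} (ii) and (iv).
\end{proof}

\section{Uniqueness of the minimal family}\label{sec:unique}

We keep the very general point $x$, and consider pointed genus 0 maps $(C,q,f)$ with $f(q)=x$.

\begin{definition}
An \emph{$x$-family} is a connected component of the smooth stack of such nonconstant maps with irreducible domain. The \emph{initial curves} of a prestable map $(C,q,f)$ are the non-contracted components that meet the connected component of $f^{-1}(x)$ containing $q$. Each is pointed by its point of intersection, and so belongs to an $x$-family.

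An $x$-family $\mathcal{A}'$ is a \emph{successor} of $\mathcal{A}$ if it contains an initial curve of a reducible stable map in the closure of $\mathcal{A}$. An $x$-family is \emph{terminal} if it has no successor, or equivalently if it is proper.
\end{definition}

A successor has smaller degree. So every $x$-family leads to at least one terminal family through a sequence of successors.

\begin{lemma}\label{lem-successor}
\begin{enumerate}
\item[(i)] Any two $x$-families, of degrees $k_1$ and $k_2$, are successors of a common $x$-family of degree $k_1+k_2$.
\item[(ii)] If a prestable map has an initial curve in $\mathcal{A}$, then every specialization of it has an initial curve in $\mathcal{A}$ or in a successor of $\mathcal{A}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Join a member of each family by a contracted component carrying $q$. The result is free, so it can be smoothed keeping $f(q)=x$.

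(ii) The initial curve specializes to a pointed connected subcurve, whose stabilization lies in the closure of $\mathcal{A}$. Its base point is $q$, or is joined to $q$ by contracted components. So its initial curves are initial curves of the whole limit.
\end{proof}

\begin{theorem}\label{thm-unique}
The manifold $X$ has exactly one minimal dominating family $M$. For general $x$, the scheme $H_x$ is irreducible of dimension $p\geq 1$.
\end{theorem}

\begin{proof}
We show by induction on the degree that each $x$-family $\mathcal{A}$ leads to exactly one terminal family $\mathsf{t}(\mathcal{A})$. Let $\mathcal{A}$ have degree $k$. We must show that all its successors have the same value of $\mathsf{t}$.

Consider a nonconstant pointed prestable map whose initial curves have total degree $<k$. By Lemma \ref{lem-successor} (i) and induction, all its initial curves have the same value of $\mathsf{t}$. We call this value the \emph{label} of the map. By Lemma \ref{lem-successor} (ii), the label is preserved when one such map specializes to another.

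Let $N$ be as in Section \ref{sec:canonical}, for the component obtained by adding a second marked point to the closure of $\mathcal{A}$. For $(C,p_1,p_2,f)\in\Sigma$, choose a subcurve $C_1\ni p_1$ in one of two ways:
\begin{enumerate}
\item[(a)] $C_1$ is the side containing $p_1$ of a node that separates the two markings;
\item[(b)] $C_1=C$, provided that $f$ is not free.
\end{enumerate}
The initial curves of $(C_1,p_1,f)$ have positive total degree $<k$. In case (a), this is because both sides of the node have positive degree by stability. In case (b), it is because initial curves are free.

The possible subcurves $C_1$ are nested, and the initial curves of a smaller one are initial curves of a larger one. So they all have the same label. Each choice of $C_1$ remains allowed after specialization. Hence the label is constant on each irreducible component of $\Sigma$, and therefore on each connected component. By Corollary \ref{cor-connected} it is constant on $\Delta$.

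Now let $\mathcal{A}'$ be a successor of $\mathcal{A}$, given by an initial curve of a reducible map. Put $p_2$ on another non-contracted component of that map. We get a point of $\Delta$ with label $\mathsf{t}(\mathcal{A}')$. This completes the induction.

By Lemma \ref{lem-successor} (i), there is only one terminal $x$-family. Every component of $H_x$, for every minimal family, is terminal. This gives uniqueness and irreducibility. Finally $p\geq 1$ by Lemma \ref{lem-degree3}.
\end{proof}

From now on $M$ is this family. We define connected components $M_e$ of the stack of free stable maps, and denote by $M_{e,m}$ their $m$-pointed versions. Let $M_1$ be the component containing $M$. The stack $M_{e,1}\times_XU$ is irreducible, because $u$ is smooth with irreducible general fiber. Let $M_{e+1}$ be the component containing its image under gluing.

By induction, $M_e$ contains every stable map whose non-contracted components are $e$ members of $M$. The closure of $M_{e,m}$ is the space $\overline{M}_{e,m}$ of the introduction.

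\section{Very twisting surfaces}\label{sec:twisting}

\begin{definition}
A free curve $b:\PP^1\rightarrow U$ is \emph{twisting} if $b^*T_u$ is ample and $\deg b^*\psi<0$.
\end{definition}

A twisting curve defines a surface ruled by members of $M$, with a section of positive self-intersection. This surface is very twisting in the sense of \cite{Sta06} and \cite{dJHS11}.

Write $H=H_x$ and $L=\psi|_H$. We shall construct twisting curves from the following statement.

\begin{proposition}\label{prop-gamma}
There is a nonconstant map $\gamma:\PP^1\rightarrow H$ such that every summand of $\gamma^*T_H$ has degree $>\frac12\deg\gamma^*L$.
\end{proposition}

A \emph{line} in $H$ is a rational curve of $L$-degree 1. Suppose that $p\geq 2$ and that $H$ is not covered by lines. By Theorem \ref{thm-AC} (ii), every rational curve through a general point of $H$ has anticanonical degree $>p$. Then $H\cong\PP^p$ by \cite{CMS02}, and $L=\cO(2)$. This case, the case $p=1$, and the list in Theorem \ref{thm-AC} (iii) are treated in Appendix \ref{sec:appendix}.

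In Sections \ref{sec:slope} and \ref{sec:GM} we assume that $p\geq 2$, and that $H$ has Picard number 1 and is covered by lines.

\subsection{A slope inequality}\label{sec:slope}

\begin{lemma}\label{lem-Zak}
Let $V$ be the cone, in a vector space $T$, over a smooth irreducible projective variety. Let $F\subset T$ be a subspace, and $W$ the closure of the image of $V$ in $T/F$. If $W$ is not a linear subspace, then
\[
\dim W\geq\dim V-\tfrac12\dim F.
\]
\end{lemma}

\begin{proof}
Put $d=\dim V-\dim W$. Let $w\in W$ be general, and let $\Pi\subset T$ be the preimage of the tangent space $T_wW$. Then $V\not\subset\Pi$, since $W$ is not linear. By generic smoothness, $\PP(\Pi)$ is tangent to $\PP(V)$ along the closure of the fiber over $[w]$, which has dimension $d$. Zak's theorem on tangencies (\cite[Theorem 3.4.17]{Laz04}), applied in the span of $V$, gives
\[
d\leq\dim\Pi-\dim V=\dim F-d.\qedhere
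\]
\end{proof}

\begin{lemma}\label{lem-slope}
Let $Q$ be a nonzero torsion-free quotient of $T_H$, and let $c$ be the degree of $c_1(Q)$ on a line. Then $c\geq\frac12(\rk Q+1)$.
\end{lemma}

\begin{proof}
Let $y\in H$ be general. The finite map $\tau$ is unramified at $y$, and it maps a line through $y$ isomorphically to a line in $\PP^{n-1}$. So the restriction of $T_H$ to such a line has the form
\begin{equation}\label{eq-standard}
\cO(2)\oplus\cO(1)^{\oplus r-2}\oplus\cO^{\oplus p-r+1},
\end{equation}
and the line is determined by its tangent direction at $y$. Hence the lines through $y$ form a smooth subscheme of $\PP(T_yH)$.

Let $V_1,V_2,\dots$ be the cones over its components. The tangent space of $V_i$ is the fiber at $y$ of the positive part of (\ref{eq-standard}); see \cite[\S 1]{Hwa01}. Theorem \ref{thm-AC} (ii) gives $r\geq(p+1)/2$, so
\begin{equation}\label{eq-dimV}
\dim V_i\geq\frac{p-1}2.
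\end{equation}

Let $W_i$ be the closure of the image of $V_i$ in the fiber $Q_y$. We claim that
\begin{equation}\label{eq-cW}
c\geq\dim W_i+1.
\end{equation}
On a general line of the $i$-th component, $Q$ is a nef vector bundle whose positive part has rank $\geq\dim W_i$. If $W_i\neq 0$, then $\cO(2)$ maps nontrivially to it, and (\ref{eq-cW}) follows. If $W_i=0$, we use that $c_1(Q)$ is positive on very free curves, so that $c\geq 1$ because $H$ has Picard number 1.

Suppose first that there are two components. They are disjoint, so their join has the expected dimension. By Terracini's lemma, general tangent spaces of $V_1$ and $V_2$ are linearly independent. By (\ref{eq-dimV}) they span a subspace of codimension $\leq 1$. Thus $\dim W_1+\dim W_2\geq\rk Q-1$, and (\ref{eq-cW}) gives the result.

Suppose now that there is one component, with cone $V$ and image $W$. If $W$ is not linear, then by Lemma \ref{lem-Zak}
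\[
\dim W\geq\frac{p-1}2-\frac{p-\rk Q}2=\frac{\rk Q-1}2,
\]
and we are done. If $W$ is linear, it is the image of the linear span $S$ of $V$. It then suffices to show that $\dim S\geq p-1$, for this gives $c\geq\rk Q$.

Assume $S\neq T_yH$. As $y$ varies, the spaces $S$ form a distribution. It is not integrable, because $H$ has Picard number 1, and its Frobenius tensor vanishes on $v\wedge T_vV$ for $v\in V$ (\cite{HM98}, \cite[\S 2]{Hwa01}). So there is a nonzero constant 2-form $\omega$ on $S$ whose contraction with the Euler field vanishes on $V$. Differentiating, we see that $\omega$ vanishes on $V$.

Let $F$ be the kernel of $\omega$. The image of $V$ in the symplectic space $S/F$ is isotropic and spans $S/F$. So it is not linear, and has dimension $\leq\frac12\dim(S/F)$. Lemma \ref{lem-Zak} now gives $\dim V\leq\frac12\dim S$. By (\ref{eq-dimV}), $\dim S\geq p-1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-gamma}}\label{sec:GM}

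We use a Grauert-M\"ulich argument for free curves, as in \cite{PRT20} and \cite{LRT23}. Since $H$ is rationally connected, there is a component $\cV$ of the space of free maps $\PP^1\rightarrow H$ such that $\ev:\cV\times\PP^1\rightarrow H$ has irreducible general fiber \cite{Kol00}. Equivalently, evaluation at $0\in\PP^1$ has irreducible general fiber.

Precomposing with a cover of $\PP^1$ that fixes $0$ maps $\cV$ to another component, compatibly with evaluation at $0$. That component is normal, so it inherits this property. We may therefore assume that $\delta=\deg\gamma^*L>2p^2$ for $\gamma\in\cV$.

For general $\gamma\in\cV$ write $\gamma^*T_H=\bigoplus\cO(a_i)$ with $a_1\geq\dots\geq a_p$. Let $j$ be the largest index with $a_j\geq a_{j+1}+2$, or $j=0$ if there is none. The first $j$ summands form a subbundle $\mathcal{E}\subset\ev^*T_H$ over an open part of $\cV$.

On $\{\gamma\}\times\PP^1$, the bundle $T_{\ev}$ is an extension of $\cO(2)$ by the kernel of $H^0(\gamma^*T_H)\otimes\cO\rightarrow\gamma^*T_H$. So its summands have degree $\geq-1$, and the second fundamental form
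\[
T_{\ev}\otimes\mathcal{E}\rightarrow\ev^*T_H/\mathcal{E}
\]
vanishes. Hence $\mathcal{E}$ descends to a saturated subsheaf of $T_H$. The quotient $Q$ satisfies $\gamma^*Q=\bigoplus_{i>j}\cO(a_i)$. Consecutive degrees in this sum differ by at most 1, so Lemma \ref{lem-slope} yields
\[
a_p\geq\frac{\deg\gamma^*Q}{\rk Q}-p\geq\frac\delta2+\frac\delta{2p}-p>\frac\delta2.
\]
This proves the proposition.\qed

\subsection{Construction of twisting curves}

\begin{theorem}\label{thm-twisting}
Let $d\geq 1$. For all sufficiently large $e$, a general curve in $M_e$ lifts to a twisting curve $b$ with $\deg b^*\psi\leq-d$.
\end{theorem}

\begin{proof}
Take $\gamma$ as in Proposition \ref{prop-gamma}. Let $\delta=\deg\gamma^*L$, and let $a>\delta/2$ be the smallest degree of a summand of $\gamma^*T_H$. Put $j=\lceil(e+1)/a\rceil$. Form a comb in $U$ whose handle is a $j$-fold cover of $\gamma$, and whose teeth are the fibers of $\pi$ through $e$ points of the handle. All components are free in $U$.

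By (\ref{eq-Tu}), $T_u$ has no cohomology on the teeth. On the handle its summands have degree $\geq ja\geq e+1$. Hence $H^1(T_u(-q_1-q_2))=0$ on the comb, for points $q_1,q_2$ of the handle. So a general smoothing $b$ is free with $b^*T_u$ ample. Moreover
\[
\deg b^*\psi=j\delta-2e\leq\delta-\Big(2-\frac\delta a\Big)e,
\]
which tends to $-\infty$.

The handle is contracted by $u$, so $u\circ b$ belongs to $M_e$. Since $H^1(b^*T_u)=0$, every small deformation of $u\circ b$ lifts.
\end{proof}

\section{A criterion for rationally connected fibers}\label{sec:criterion}

\begin{lemma}\label{lem-Hodge}
Let $h:Z\rightarrow X$ be a surjective morphism from a smooth projective variety, such that no component of a general fiber is uniruled. Suppose that $h$ is smooth along a very free curve $c:\PP^1\rightarrow Z$, and that $c^*T_h$ is nef. Then $h$ is generically finite.
\end{lemma}

\begin{proof}
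We replace $c$ by a general deformation. Let $r$ be the relative dimension. The canonical class of a general fiber is pseudo-effective \cite{BDPP13}, hence so is $K_{Z/X}$ \cite{BP08}. On the other hand $K_{Z/X}\cdot c=-\deg c^*T_h\leq 0$. So $K_{Z/X}\cdot c=0$, and $c^*T_h$ is trivial.

\emph{Step 1: a relative top form.} Let $A$ be ample. The deformations of $c$ through a general point $z$ cover $Z$. So a nonzero section of $mK_{Z/X}+A$ has multiplicity at most $A\cdot c$ at $z$, and $h^0(mK_{Z/X}+A)$ is bounded in $m$. Thus $K_{Z/X}$ has numerical dimension 0. By \cite[V.1.12]{Nak04} it is numerically equivalent to an effective $\mathbb{R}$-divisor, and hence to an effective $\QQ$-divisor.

As $Z$ is rationally connected, some multiple $mK_{Z/X}$ has a nonzero section. This section has no zeros on $c$. The cover obtained by taking its $m$-th root is therefore \'etale along $c$, and $c$ lifts to it. We replace $Z$ by a resolution of a component of this cover. The hypotheses are preserved, and now there is a nonzero $\Omega\in H^0(Z,K_{Z/X})$.

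\emph{Step 2: flatness.} Let $X_0\subset X$ be a dense open set over which $h$ is smooth. Then $\Omega$ defines a holomorphic section $[\Omega]$ of the Hodge bundle $F^r$ of $R^rh_*\CC$ over $X_0$. We claim that it is flat.

The small deformations of $c$ lying over the fixed curve $h\circ c$ form a smooth variety $P$ of dimension $r$. The evaluation map $\varphi_t$ at $t\in\PP^1$ is \'etale from $P$ to the fiber of $h$ through $c(t)$. The pullback of $\Omega$ to $P\times\PP^1$ is a section of $\mathrm{pr}_1^*K_P$. So the form $\Omega_P=\varphi_t^*\Omega$ does not depend on $t$.

For general $t$, let $Z_t$ be the component of the fiber containing $c(t)$. Let $\overline{P}$ be a smooth projective model of $P$. The form $\Omega_P$ is holomorphic on $\overline{P}$, being pulled back from $Z_t$. For general $t$, the closures $\Gamma_t\subset\overline{P}\times Z_t$ of the graphs of $\varphi_t$ form a flat family, and
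\[
[\Omega|_{Z_t}]=\frac1{\deg\varphi_t}\,\Gamma_{t*}[\Omega_P].
\]
Hence this class is flat in $t$. Since $c$ is very free, its tangent vector at $t$ is a general tangent vector of $Z$. The claim follows.

By the global invariant cycle theorem \cite{Del71}, the map $H^r(Z,\CC)\rightarrow H^0(X_0,R^rh_*\CC)$ is a surjection of Hodge structures. So $[\Omega]$ comes from a nonzero holomorphic $r$-form on $Z$. As $Z$ is rationally connected, $r=0$.
\end{proof}

In the rest of the paper we assume that $X$ has Picard number 1. Then two general points of $X$ are joined by a chain of members of $M$ (\cite[IV.4.14]{Kol96}). Consequently, a general curve in $M_e$ is very free for large $e$.

\begin{proposition}\label{prop-criterion}
Let $g:W\rightarrow X$ be a smooth morphism from an irreducible, rationally connected, separated Deligne-Mumford stack of finite type. Suppose that there is a curve $b:\PP^1\rightarrow W$ such that $g\circ b$ belongs to $M$ and $b^*T_g$ is nef. Then the general fiber of $g$ is irreducible and rationally connected.
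\end{proposition}

\begin{proof}
Let $W\dashrightarrow Z\xrightarrow{h}X$ be the relative maximal rationally connected fibration, with $Z$ smooth and projective. Then $Z$ is rationally connected, and by \cite{GHS03} no component of a general fiber of $h$ is uniruled. We must show that $h$ is birational.

The curve $b$ is free, so its general deformation maps to a curve in $Z$. Along this curve $h$ is smooth. The bundle $T_h$ is nef on it, because $T_g\rightarrow T_h$ is generically surjective there. Let $\cV$ be the family of general deformations of this curve in $Z$. Since $H^1(T_h(-1))=0$ and $H_x$ is irreducible, we have:
\begin{enumerate}
\item[$(*)$] for general $z\in Z$, a general member of $M$ through $h(z)$ lifts to a member of $\cV$ through $z$.
\end{enumerate}

Let $\varphi:Z\dashrightarrow R$ be the quotient by chains of members of $\cV$ (\cite[IV.4.17]{Kol96}). General members avoid its indeterminacy locus, so after blowing up we may assume that $\varphi$ is a morphism. Let $Z_1$ be a general fiber of $\varphi$, and $h_1=h|_{Z_1}$. By $(*)$, general chains of members of $M$ lift, so $h_1$ is surjective. Its general fibers pass through very general points of fibers of $h$. So their components are not uniruled.

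Smoothing a chain through two general points of $Z_1$, we get a very free curve $c$ in $Z_1$ along which $h$ is smooth and $T_h$ is nef. The curve $h\circ c$ is very free in $X$. The positive part of $c^*T_Z$ is $c^*T_{Z_1}$, and it surjects onto $(h\circ c)^*T_X$ because $H^1(c^*T_h(-1))=0$. So $h_1$ is smooth along $c$, and there is an exact sequence
\[
0\rightarrow c^*T_{h_1}\rightarrow c^*T_h\rightarrow\cO^{\oplus\dim R}\rightarrow 0.
\]
It follows that $c^*T_{h_1}$ is nef. By Lemma \ref{lem-Hodge}, $h_1$ is generically finite.

By $(*)$, a general member $\ell$ of $M$ lifts through every point of a general fiber of $h_1$. So the finite part of the Stein factorization of $h_1$ splits completely over $\ell$. Since $X$ has Picard number 1, a general $\ell$ meets any given prime divisor, transversally and at general points. Hence there is no branch divisor. By purity and the simple connectedness of $X$, the map $h_1$ is birational.

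Thus $(h,\varphi):Z\rightarrow X\times R$ is birational. The variety $R$ is rationally connected, and it is not uniruled because it is birational to a general fiber of $h$. So $R$ is a point.
\end{proof}

\section{Rational simple connectedness}\label{sec:RSC}

We first treat the spaces without point conditions, and then impose the conditions one at a time.

\subsection{No point conditions}

\begin{lemma}\label{lem-base}
The stack $M_{e,1}$ is rationally connected for $e\geq 2$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm-twisting} there is a twisting curve $b$ such that $u\circ b$ is very free. Attaching $e$ members of $M$ to a contracted curve defines a gluing map
\[
\Mbar_{0,e+1}\times(U\times_X\dots\times_XU)\rightarrow M_{e,1}.
\]
Its normal bundle is $\bigoplus_{i=1}^e\mathbb{L}_i^{-1}\otimes\psi_i^{-1}$. Here $\mathbb{L}_i$ is the $i$-th cotangent line on $\Mbar_{0,e+1}$, and $\psi_i$ comes from the $i$-th factor $U$.

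Let $c$ be a very free curve in $\Mbar_{0,e+1}$, constant if $e=2$. The tangent bundle of the source is ample on $(c,b,\dots,b)$. After replacing $b$ by a cover of large degree, the normal bundle is ample too. So $M_{e,1}$ contains a very free curve.
\end{proof}

\subsection{A curve with nef relative tangent bundle}

Fix $m\geq 1$. Let $W_e\subset M_{e,m}$ be the open substack where $H^1(f^*T_X(-p_1-\dots-p_m))=0$. The map $\ev:W_e\rightarrow X^m$ is smooth. For large $e$ the stack $W_e$ is nonempty: it contains a free curve with $m$ very free curves attached, each carrying one marked point.

\begin{lemma}\label{lem-nefcurve}
Let $e$ be large. Let $W\subset W_{e+1}$ be a general fiber of $(\ev_1,\dots,\ev_{m-1})$, and $g=\ev_m|_W$. Then there is a curve $b:\PP^1\rightarrow W$ such that $g\circ b$ belongs to $M$ and $b^*T_g$ is nef.
\end{lemma}

\begin{proof}
Let $T$ be the relative tangent bundle of $W_{e+1}\rightarrow X^m$. It restricts to $T_g$ on $W$. Let $f:(C,p_1,\dots,p_m)\rightarrow X$ be a general point of $W_e$, and let $V$ be the relative tangent space of $W_e\rightarrow X^m$ at $f$. We take for $W$ the fiber over $(f(p_1),\dots,f(p_{m-1}))$.

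By Theorem \ref{thm-twisting}, $f$ lifts to a twisting curve $\sigma:C\rightarrow U$ with $\deg\sigma^*\psi<2-m$. Let $\ell$ be the pointed curve $\sigma(p_m)$. We construct two rational curves in $W$.
\begin{itemize}
\item $B_v\cong C$: at the point $t\in C$, attach the curve $\sigma(t)$ to $f$.
\item $B_h\cong\ell$: attach $\ell$ to $f$ at $p_m$, and let the $m$-th marked point move along $\ell$.
\end{itemize}
They meet at the stable map $w$ in which $C$ and $\ell$ are joined by a contracted component carrying the $m$-th marked point. The map $g$ contracts $B_v$, and its restriction to $B_h$ is $\ell$.

The curve $B_v$ lies in the boundary divisor obtained by attaching a member of $M$ to a point of the universal curve over $W_e$. So $T|_{B_v}$ has a filtration whose successive quotients, starting from the smallest subbundle, are
\[
\sigma^*T_u,\qquad T_C,\qquad V\otimes\cO,\qquad T_C(-p_1-\dots-p_m)\otimes\sigma^*\psi^{-1}.
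\]
All are ample except the third, which is trivial. Let $q\neq w$ be a point of $B_v$. Then $H^1(B_v,T(-q))=0$. Moreover, the values at $w$ of the sections of $T(-q)$ contain the first two steps of the filtration, and surject onto the last quotient.

Deforming $f$ with all the points $f(p_i)$ fixed, and keeping $\ell$ fixed, gives sections of $T|_{B_h}$. Their values at $w$ are tangent to the boundary divisor and surject onto $V$. Therefore the map
\begin{equation}\label{eq-span}
H^0(B_v,T(-q))\oplus H^0(B_h,T)\rightarrow T_w
\end{equation}
is surjective.

Next we show that $H^1(B_h,T)=0$. The curve $B_h$ is one of the two components of a fiber of the map that forgets the $m$-th point. So its normal bundle in $W$ is the sum of $\cO(-1)$ and a trivial bundle, and $H^1(B_h,T_W)=0$. Every deformation of $\ell$ lifts to a deformation of $B_h$ in $W$, because $f(p_m)$ can be moved freely while the other $f(p_i)$ stay fixed. Thus $H^0(B_h,T_W)\rightarrow H^0(B_h,g^*T_X)$ is surjective, which gives the vanishing.

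Together with (\ref{eq-span}), this shows that $H^1(B,T(-q))=0$ on the nodal curve $B=B_v\cup_wB_h$. We also have $H^1(B,g^*T_X(-q))=0$. So $B$ deforms to a curve $b$ in $W$ with $b^*T_g$ nef. The curve $g\circ b$ is a small deformation of $\ell$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}\label{thm-RSC}
Let $X$ be a 2-Fano manifold of Picard number 1. For every $m\geq 1$ and all sufficiently large $e$, the map $\ev:\overline{M}_{e,m}\rightarrow X^m$ is surjective, and its general fiber is irreducible and rationally connected.
\end{theorem}

\begin{proof}
It suffices to consider the dense open substack $W_{e+1}$, which dominates $X^m$. We use induction on $m$. Let $W$ and $g$ be as in Lemma \ref{lem-nefcurve}.

If $m=1$, then $W$ is rationally connected by Lemma \ref{lem-base}. If $m\geq 2$, then $W$ is birational to the universal curve over a general fiber of $M_{e+1,m-1}\rightarrow X^{m-1}$. This fiber is irreducible and rationally connected by induction, hence so is $W$ by \cite{GHS03}.

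By Lemma \ref{lem-nefcurve} and Proposition \ref{prop-criterion}, the general fiber of $g$ is irreducible and rationally connected. It is the general fiber of $W_{e+1}\rightarrow X^m$.
\end{proof}

\appendix

\section{The remaining cases of Proposition \ref{prop-gamma}}\label{sec:appendix}

For a curve $\gamma$ in $H$, let $\delta=\deg\gamma^*L$, and let $a$ be the smallest degree of a summand of $\gamma^*T_H$. We need $2a>\delta$. Recall that $T_{\PP^s}$ restricts to $\cO(s+1)^{\oplus s}$ on a rational normal curve, and that $T_{Q^{s+1}}$ restricts to $\cO(2)^{\oplus s+1}$ on a general conic.

\begin{enumerate}
\item[(i)] If $p=1$, then $H=\PP^1$ and $\deg L\leq 3$ by Theorem \ref{thm-AC} (ii). The identity map has $a=2$.
\item[(ii)] If $(H,L)=(\PP^p,\cO(2))$, a rational normal curve has $a=p+1$ and $\delta=2p$.
\item[(iii)] If $H=\PP^s\times\PP^{s'}$, take in each factor a cover of a rational normal curve, of total degree $ss'$. Then $a>ss'$ and $\delta=2ss'$.
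\item[(iv)] If $H=\PP^s\times Q^{s+1}$, take a double cover of a rational normal curve and an $(s+1)$-fold cover of a conic. Then $a=2s+2$ and $\delta=4s+2$.
\item[(v)] The variety $\PP_{\PP^{s+1}}(\cO(2)\oplus\cO(1)^{\oplus s})$ is the blow-up of $\PP^{2s+1}$ along $\PP^{s-1}$, and $L=\cO(2)(-E)$ with $E$ the exceptional divisor. A rational normal curve missing the center has $a=2s+2$ and $\delta=4s+2$.
\item[(vi)] If $H=\PP_{\PP^{s+1}}(T_{\PP^{s+1}})$, put $a_0=(s+1)(s+2)$. On an $(s+1)$-fold cover of a rational normal curve, $T_{\PP^{s+1}}$ becomes $\cO(a_0)^{\oplus s+1}$, and $H$ pulls back to $\PP^1\times\PP^s$. Take the section given by an $(s+2)$-fold cover of a rational normal curve in $\PP^s$. The relative tangent bundle restricts to $\cO(a_0)^{\oplus s}$. So $a=a_0$ and $\delta=a_0+s(s+2)<2a_0$.
\end{enumerate}

\end{document}
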